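# UNIRATIONALITY OF DEL PEZZO SURFACES OF DEGREE TWO OVER $C_1$ FIELDS AND IN POSITIVE CHARACTERISTIC

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Festi and van Luijk completed the proof that del Pezzo surfaces of degree two over finite fields are unirational. We extend this to all perfect $C_1$ fields. Over an arbitrary field of characteristic at least five, we show that a rational hyperflex of the branch quartic implies unirationality, which settles one of the two cases left open by Gao and Shramov. The same method shows that, in characteristic at least seven, a del Pezzo surface of degree one is unirational if it has a cuspidal anticanonical curve over the ground field.

## 1. INTRODUCTION

A surface $X$ over a field $k$ is called *unirational* if it admits a dominant rational map $\mathbb{P}^2\dashrightarrow X$ over $k$. It is a *del Pezzo surface* if it is smooth, projective and geometrically integral with $-K_X$ ample, and then $K_X^2$ is its *degree*. In degree at least 3, unirationality is equivalent to the existence of a rational point; see [Man86, Kol02] and the references in [FvL14]. Whether this holds in degree 2 is an open problem.

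For finite fields it does. Salgado, Testa, and Várilly-Alvarado [STVA14] treated all surfaces of degree 2 but three, and Festi and van Luijk [FvL14] found explicit rational curves on those three. Our first main theorem extends their result to a much larger class of fields.

**Theorem 1.1.** *Let $k$ be a field over which every smooth conic has a rational point. If the characteristic is $2$ or $3$, assume that $k$ is perfect. Then every del Pezzo surface of degree $2$ over $k$ with a rational point is unirational. In particular, every del Pezzo surface of degree $2$ over a perfect $C_1$ field is unirational.*

The first statement applies, for example, to the maximal abelian extension of $\mathbb{Q}$.

Over general fields of characteristic not 2, the following is known. A del Pezzo surface $X$ of degree 2 is a double cover $\pi\colon X\to\mathbb{P}^2$, branched over a smooth quartic $B$. Let $P\in X(k)$ and $Q=\pi(P)$. If $Q\notin B$, then $X$ is unirational by work of Manin [Man86], of Salgado, Testa, and Várilly-Alvarado [STVA14], and of Gao [Gao26]. For $Q\in B$, Shramov [Shr26] proves unirationality except in two cases:

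- $Q$ is a *hyperflex*, that is, its tangent line meets $B$ only at $Q$;
- $Q$ is fixed by an involution of $B_{\overline k}$.

Our second main theorem removes the first exception in positive characteristic, with no assumption on conics.

**Theorem 1.2.** *Let $k$ be a field of characteristic $p>0$, assumed perfect if $p\le 3$. Let $X$ be a del Pezzo surface of degree $2$ over $k$ with $X(k)\neq\emptyset$. Then $X$ is unirational in each of the following cases.*

1. *We have $p=2$.*
2. *We have $p>2$, and $B$ has a $k$-rational hyperflex.*
3. *We have $p>2$, and $B_{\overline k}$ has no involution.*

The three surfaces of [FvL14] all fall under case (2); see Remark 3.5. The method used for $p\geq5$ also applies in degree 1, where the first unirational examples of Picard rank one were found only recently [CLOP26].

**Theorem 1.3.** *Let $X$ be a del Pezzo surface of degree $1$ over a field $k$ of characteristic $p\ge 7$. If $|-K_X|$ contains a cuspidal curve defined over $k$, then $X$ is unirational.*

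We do not settle the problem in degree 2 over all fields. Remark 5.2 lists the cases that remain.

Section 2 collects the earlier results that we need. In Section 3 we treat the characteristics 0, 2, and 3, mostly by means of curves in affine space that meet the surface in a single point. This method was used in degree 1 by Ulas [Ula08] and by Salgado and van Luijk [SvL14]. There it leads in general to a parameter curve of genus one; here the genus turns out to be zero.

In Section 4 we treat characteristic $p\geq5$. Shramov's proof applies the group law to a rational bisection of a Halphen pencil of index 2, and that pencil does not exist at a hyperflex. We use instead a one-parameter family of Halphen pencils of index $p$. The main work is to show that the resulting multisection is separable and not torsion. The theorems above are deduced in Section 5.

## 2. DEL PEZZO SURFACES OF DEGREE TWO

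Let $X$ be a del Pezzo surface of degree 2 over $k$. It is given in $\mathbb{P}(1,1,1,2)$ by an equation
$$w^2+fw=g,$$
with $f,g\in k[x,y,z]$ homogeneous of degrees 2 and 4, and $\pi$ is the projection to $(x:y:z)$; see [FvL14, Section 2]. In characteristic 2 we have $f\ne0$. In other characteristics we take $f=0$, so that $B$ is given by $g=0$.

**Lemma 2.1** ([STVA14, Theorem 3.2]). *Suppose that $k$ is perfect or has characteristic not $2$. If there is a nonconstant morphism $\mathbb{P}^1\to X$ over $k$, then $X$ is unirational.*

**Theorem 2.2** ([Gao26, Corollary 2], [Shr26, Theorem 1.3]). *Suppose that the characteristic is not $2$. Let $P\in X(k)$ and $Q=\pi(P)$. Then $X$ is unirational if $Q\notin B$. It is also unirational if $Q\in B$ is neither a hyperflex nor fixed by an involution of $B_{\overline k}$.*

The next two lemmas describe the excluded points. In both, the characteristic is not 2.

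**Lemma 2.3.** *If $B$ has a $k$-rational hyperflex, then $X$ has an open subset isomorphic to the affine surface*
$$w^2=z^3+a_2(x)z^2+a_4(x)z+a_6(x),\qquad \deg a_2\le1,\quad\deg a_4\le2,\quad\deg a_6=4. \tag{1}$$
*If the characteristic is not $3$, then we may take $a_2=0$.*

*Proof.* Move the hyperflex to $(0:0:1)$. Since $B$ is smooth, the coefficient of $z^3$ in $g$ is a nonzero linear form, which we take to be $y$. Then $g(x,0,z)$ is a nonzero multiple of $x^4$, and setting $y=1$ gives (1). Replacing $z$ by $z-a_2/3$ preserves the conditions on the degrees. □

**Lemma 2.4.** *Suppose that $Q\in B(k)$ is fixed by an involution of $B_{\overline k}$ and is not a hyperflex. Let $T$ be the tangent line at $Q$. Then the normalisation of $\pi^{-1}(T)$ is a smooth conic over $k$.*

*Proof.* As $B$ is canonically embedded, we may choose coordinates over $\overline k$ in which the involution is $x\mapsto -x$. The form $g$ is not divisible by $x$, so it is even in $x$, say $g=cx^4+g_2(y,z)x^2+g_4(y,z)$. Smoothness gives $c\ne0$. Hence $Q$ lies on the line $x=0$, and we may assume $Q=(0:0:1)$. Then $T$ is the line $y=0$ and $g(x,0,z)=x^2(cx^2+az^2)$, with $a\ne0$ because $Q$ is not a hyperflex.

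It follows that over $k$ we have $g|_T=l^2q$, with $l$ linear and $q$ a quadratic form with distinct roots. The normalisation is the conic $(w/l)^2=q$. □

## 3. CHARACTERISTIC ZERO, TWO, AND THREE

In this section $k$ is infinite. A statement holds for *general* $r\in k^*$ if it holds for all but finitely many $r$.

### 3.1. Curves that meet the surface once.

Assume that the characteristic is not 2 and that $X$ is given by (1). Let $c\neq0$ be the leading coefficient of $a_6$, and let $\kappa$ be the coefficient of $x^2$ in $a_4$. Fix $r\in k^*$ and substitute
$$x=u+rs,\qquad z=s^2+v .$$
Let $\alpha_i,\beta_i,\gamma_i\in k[u]$ be the coefficients of $s^i$ in $a_2(u+rs)$, $a_4(u+rs)$, and $a_6(u+rs)$, respectively. The right-hand side of (1) becomes $G=s^6+\sum_{i\le5}G_is^i$, with
$$\begin{aligned}
G_5&=\alpha_1, & G_2&=3v^2+(2\alpha_0+\beta_2)v+\beta_0+\gamma_2,\\
G_4&=3v+\alpha_0+\beta_2+\gamma_4,\quad & G_1&=\alpha_1v^2+\beta_1v+\gamma_1,\\
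G_3&=2\alpha_1v+\beta_1+\gamma_3, & G_0&=v^3+\alpha_0v^2+\beta_0v+\gamma_0 .
\end{aligned}$$
Set $w=s^3+w_2s^2+w_1s+w_0$, where
$$w_2=\tfrac12G_5,\qquad w_1=\tfrac12(G_4-w_2^2),\qquad w_0=\tfrac12G_3-w_1w_2 .$$
Then $G-w^2=F_2s^2+F_1s+F_0$, with
$$F_2=G_2-w_1^2-2w_0w_2,\qquad F_1=G_1-2w_0w_1,\qquad F_0=G_0-w_0^2 .$$
Let $\Gamma$ be a geometrically integral curve in $\mathbb{A}^2(u,v)$ on which $F_2$ vanishes. If $F_1$ does not vanish identically on $\Gamma$, then taking $s=-F_0/F_1$ gives a rational map $\rho\colon\Gamma\dashrightarrow X$.

**Lemma 3.1.** *Suppose that $\overline k(\Gamma)$ has a place at which $u$ has a pole and $v/u$ does not. Then $\rho$ is defined and nonconstant.*

*Proof.* The element $w_2$ is constant, and $w_0,w_1$ have total degree at most 1 in $u,v$. So the terms of highest total degree in $F_1$ and $F_0$ are $4cru^3$ and $cu^4$. Hence $F_1$ is nonzero on $\Gamma$, and at the given place $s$ has a pole of the same order as $u$. Therefore $z=s^2+v$ has a pole there. □

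**Proposition 3.2.** *Suppose that $k$ has characteristic $0$ and that $X$ is given by (1) with $a_2=0$. Then there is a nonconstant morphism from a smooth conic over $k$ to $X$. If $\kappa\ne0$ and the quaternion algebra $(-3\kappa,-2c)$ splits over $k$, then $X$ is unirational.*

*Proof.* Completing the square gives $F_2=\frac34\left(v-\frac13\kappa r^2-cr^4\right)^2+q(u)$, where
$$q(u)=a_4(u)+\tfrac12r^2a_6''(u)-\tfrac13\kappa^2r^4-\kappa cr^6-c^2r^8 .$$
The coefficient of $u^2$ in $q$ is $\kappa+6cr^2$. The discriminant of $q$ is a polynomial in $r$ with leading term $24c^3r^{10}$. So for general $r$, the projective closure of $F_2=0$ is a smooth conic. Its points at infinity satisfy $3v^2+4(\kappa+6cr^2)u^2=0$, so Lemma 3.1 applies.

These two points are rational if $-3\kappa-18cr^2$ is a square. Under the last hypothesis this happens for infinitely many $r\in k$, and we conclude by Lemma 2.1. □

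**Proposition 3.3.** *Suppose that $k$ has characteristic $3$ and that $X$ is given by (1). If $a_2\ne0$ or $a_4$ is not constant, then $X$ is unirational.*

*Proof.* Take $r$ general. In characteristic 3 we have $F_2=L(u)v+N(u)$, with $\deg N\le2$ and
$$L=2a_2(u)+\kappa r^2-\alpha_1^2 .$$
By Lemma 2.1, it suffices to find a rational curve $\Gamma$ for which $\rho$ is defined and nonconstant. If $a_2$ is not constant, then $\deg L=1$, and Lemma 3.1 applies to the curve $v=-N/L$.

Now suppose that $a_2$ is constant. Then $w_2=0$, the polynomials $L$, $w_1$, and $\gamma_2$ are constant, and $w_0$ is a polynomial of degree at most 1 in $u$ alone. Moreover, $N-a_4(u)$ is constant. There are three cases.

- Suppose $\kappa=0$ and $a_2\neq0$. Then $L\ne0$ and $\deg N\le1$, so Lemma 3.1 applies to $v=-N/L$.
- Suppose $\kappa\ne0$. Then $L\neq0$, and $v=-N/L$ is quadratic in $u$. On this curve $F_0$ has degree 6, while $F_1$ has leading term $r(c+\kappa^2/L)u^3$, which is nonzero for general $r$. So $x=u+rs$ is nonconstant.
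- Suppose $\kappa=a_2=0$. Then $L=0$ and $\deg N=1$. Let $\Gamma$ be the line $N(u)=0$. On it, $F_1$ and $F_0$ have degrees 1 and 3 in $v$, so $x$ is nonconstant. □

### 3.2. The remaining hyperflexes in characteristic three.

If $a_2=0$ and $a_4$ is constant, then a translation in $x$ turns (1) into
$$w^2=z^3+az+cx^4+b_2x^2+b_1x+b_0 \tag{2}$$
with $c\ne0$. Smoothness implies $a\ne0$. For these surfaces we construct rational curves over an extension of $k$ and add up their conjugates.

**Proposition 3.4.** *If $k$ is perfect of characteristic $3$, then the surface (2) is unirational.*

*Proof.* Let $\mu\in\overline k$ satisfy $a\mu^8+b_2\mu^6=c^2$. Set $\ell=k(\mu)$ and $d=[\ell:k]$. For $\xi\in\ell$, the substitution
$$z=\mu^2x^2+\xi x+y,\qquad w=\mu^3x^3-\mu^{-3}(cx+\xi^3) \tag{3}$$
turns (2) into
$$y^3+ay=mx+n,\qquad\text{with}\quad m=-(c\mu^{-6}\xi^3+a\xi+b_1),\quad n=\mu^{-6}\xi^6-b_0 . \tag{4}$$
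We use subscripts $1,\dots,d$ for the images under the $k$-embeddings $\ell\to\overline k$. Every nontrivial $\mathbb{F}_3$-linear combination of the $m_i$ is a nonzero polynomial in $\xi_1,\dots,\xi_d$. As $k$ is infinite, the tuples $(\xi_1,\dots,\xi_d)$ with $\xi\in\ell$ are Zariski dense in $\mathbb{A}^d$. So we may choose $\xi$ such that the $m_i$ are linearly independent over $\mathbb{F}_3$.

Let $\Gamma\subset\mathbb{A}^1\times\operatorname{Res}_{\ell/k}\mathbb{A}^1$ be the curve over $k$ defined by (4). Over $\overline k$ it is given by
$$y_i^3+ay_i=m_ix+n_i\qquad(1\le i\le d),$$
so it is étale over the $x$-line. By Artin–Schreier theory and the independence of the $m_i$, this cover is connected, with group $(\mathbb{Z}/3\mathbb{Z})^d$. Thus $\Gamma_{\overline k}$ is a coset of a smooth connected one-dimensional subgroup of $\mathbb{G}_a^{d+1}$, and is therefore isomorphic to $\mathbb{A}^1$. Since $k$ is perfect, the unique point at infinity is rational. Hence $\Gamma$ is a rational curve over $k$.

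View (2) as an elliptic curve $E$ over $k(x)$. The conjugates of (3) give points $P_1,\dots,P_d\in E(\overline k(\Gamma))$. They are permuted by $\operatorname{Gal}(\overline k/k)$, so their sum $\Sigma$ lies in $E(k(\Gamma))$. The automorphism $y_1\mapsto y_1+\sqrt{-a}$ of $\overline k(\Gamma)$ over $\overline k(x)$ moves $P_1$ and fixes the other $P_i$. It therefore moves $\Sigma$, which shows that $\Sigma\neq0$. So $\Sigma$ defines a rational map $\Gamma\dashrightarrow X$ over the $x$-line. This map is nonconstant, and Lemma 2.1 applies. □

*Remark* 3.5. The surfaces $X_1$ and $X_2$ of [FvL14] take the form (2) when we set $y=1$. The surface $X_3$ does so after a change of coordinates, since the Hermitian form $x^4+y^4+z^4$ over $\mathbb{F}_9$ is equivalent to $x^4+y^3z+yz^3$.

### 3.3. Characteristic two.

**Proposition 3.6.** *If $k$ is perfect of characteristic $2$, then every del Pezzo surface $X$ of degree $2$ over $k$ is unirational.*

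*Proof.* By Lemma 2.1, it suffices to find a nonconstant morphism $\mathbb{P}^1\to X$.

Suppose first that the conic $f=0$ contains a rational curve over $k$, with parameter $t$. After the substitution $t=s^2$, the restriction of $g$ to this curve is a square. So the parametrisation lifts to $X$, and we are done.

Smooth conics over $k$ have rational points, because $k$ is perfect of characteristic 2. We may therefore assume that $f=0$ is a pair of distinct conjugate lines, meeting at $(0:0:1)$. We now normalise the equation.

After adding a multiple of $z^2$ to $w$, we have $g(0,0,1)=0$. By smoothness, the coefficient of $z^3$ in $g$ is nonzero, and we take it to be $y$. After adding a multiple of $xz$ to $w$, the monomial $x^2z^2$ does not occur in $g$. On $y=1$, the surface is then given by the vanishing of
$$F=w^2+(h_2x^2+h_1x+h_0)w+z^3+(\alpha x+\beta)z^2+a_4(x)z+a_6(x),$$
with $\deg a_4\le3$ and $\deg a_6\le4$. We have $h_2\ne0$, as $f$ is irreducible over $k$.

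Let $\delta$ be the coefficient of $x^3$ in $a_4$, and set $e=h_2+\delta$. Replacing $x$ by $rx$ multiplies $h_i$ by $r^i$ and $\delta$ by $r^3$. Doing this for general $r$, we may assume that $e(h_1e+h_2^3)\ne0$.

Substitute $z=x^2+(e+\alpha)x+v$ and $w=x^3+tx^2+w_1x+w_0$. Then $F=\sum_{i\le4}F_ix^i$, with
$$\begin{aligned}
F_4&=v+t^2+h_2t+\text{constant},\\
F_3&=h_2w_1+h_1t+\delta v+\text{constant},\\
F_2&=h_2w_0+w_1^2+v^2+(\text{terms of degree}\le1\text{ in }t,v,w_1),\\
F_1&=h_1w_0+ev^2+(\text{terms of degree}\le1\text{ in }v,w_1),\\
F_0&=w_0^2+h_0w_0+(\text{a cubic polynomial in }v).
\end{aligned}$$
The equations $F_4=F_3=F_2=0$ determine $v,w_1,w_0\in k[t]$. Up to lower terms we find $v=t^2$, $w_1=\delta h_2^{-1}t^2$, and $w_0=e^2h_2^{-3}t^4$. So $F_1$ has leading term $e(h_1e+h_2^3)h_2^{-3}t^4$, and $F_0$ has degree 8. Taking $x=F_0/F_1$ gives the required nonconstant map. □

## 4. HALPHEN PENCILS OF INDEX $p$

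In this section $k$ is any field of characteristic $p\ge5$. We prove the following statement.

**Theorem 4.1.** *Let $\varepsilon\in\{1,2\}$, with $(p,\varepsilon)\ne(5,1)$. Let $a,b\in k[x]$ satisfy $\deg a\le4-\varepsilon$ and $\deg b=6-\varepsilon$. If the affine surface*
$$U\colon\ w^2=z^3+a(x)z+b(x)$$
*is smooth, then it is unirational over $k$.*

### 4.1. The pencil.

Take the closure of $U$ in $\mathbb{P}(1,1,2,3)$, with coordinates $x,y,z,w$. It is smooth outside the point $(1:0:0:0)$. That point is smooth if $\varepsilon=1$. If $\varepsilon=2$, it is a singularity of type $A_2$, which we resolve by blowing it up. In both cases we obtain a smooth projective geometrically rational surface $S$ with $-K_S$ nef and $K_S^2=1$.

The divisor $D=S\setminus U$ given by $y=0$ is reduced and anticanonical. It has Kodaira type II if $\varepsilon=1$ and type IV if $\varepsilon=2$. Let $D_0\subset D$ be the strict transform of the curve $w^2=z^3$. It contains the base point $o=(0:0:1:1)$ of $|-K_S|$. We have $\operatorname{Pic}^0(D_{\overline k})\cong\mathbb{G}_a$, and $q\mapsto\mathcal{O}_D(q-o)$ identifies the smooth points of $D$ on $D_0$ with this group.

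Let $\mu$ be a variable, set $K=k(\mu)$, and let $\Omega$ be an algebraic closure of $K$. Let $Y$ be the blow-up of $S_K$ at
$$q=(1:0:\mu^2:\mu^3)\in D_0 ,$$
with exceptional curve $M\cong\mathbb{P}^1_K$. We write $D$ also for the strict transform of $D$. Then $D\sim-K_Y$, $D\cdot M=1$, and $Y\setminus(D\cup M)=U_K$.

The first part of the next lemma is the usual construction of a Halphen pencil; compare [HL88, CD12].

**Lemma 4.2.** *There is a morphism $t\colon Y\to\mathbb{P}^1_K$ with fiber $pD$ above $\infty$. It is a relatively minimal fibration whose generic fiber is smooth of genus one. All its geometric fibers other than $pD$ are integral.*

*Proof.* On $Y$ we have $\mathcal{O}_D(D)=\mathcal{O}_D(o-q)$, which has order $p$. So $\mathcal{O}_D(nD)$ has no cohomology for $0<n<p$. From $H^1(Y,\mathcal{O}_Y)=0$ and the exact sequences
$$0\to\mathcal{O}_Y((n-1)D)\to\mathcal{O}_Y(nD)\to\mathcal{O}_D(nD)\to0,$$
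we find that $|pD|$ is a pencil without base points. This defines $t$. The fibers are connected, since the pencil is complete. Their components have intersection number zero with $K_Y$, so $t$ is a relatively minimal fibration of arithmetic genus one. Its generic fiber is smooth because $p\geq5$; see [Tat52].

Let $Z$ be a component of another fiber over $\Omega$, and set $n=Z\cdot M$. Then $n>0$, since the affine surface $U_\Omega$ contains no complete curve. We have $Z\sim Z_0-nM$ for some $Z_0\in\operatorname{Pic}S_\Omega=\operatorname{Pic}S_{\overline k}$. As $Z$ is disjoint from $D$, the class of $\mathcal{O}_D(n(q-o))$ is defined over $\overline k$. But $q-o$ corresponds to an element of $\mathbb{G}_a(\Omega)$ that is transcendental over $\overline k$. Hence $p$ divides $n$. The whole fiber has intersection number $p$ with $M$, so it equals $Z$. □

The restriction $t|_M\colon M\to\mathbb{P}^1$ has degree $p$ and is totally ramified above $\infty$.

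### 4.2. The multisection is separable.

Set $s=w/z$, so that $z=s^2-a/z-b/z^2$. For the moment, regard $a$ and $b$ as variables of weights 4 and 6, and give $s,z,w$ the weights $1,2,3$. Solving recursively, we find
$$z\in s^2\bigl(1+(as^{-4},bs^{-6})\,\mathbb{F}_p[[as^{-4},bs^{-6}]]\bigr). \tag{5}$$
In particular, the expansion of $wz^i$ starts with $s^{2i+3}$ and contains only odd powers of $s$. Hence some $\mathbb{F}_p[a,b]$-linear combination $\Phi$ of the $wz^i$, homogeneous of weight $p$, has an expansion
$$\Phi=s^p+h_1s+h_{-1}s^{-1}+h_{-3}s^{-3}+\cdots,$$
with $h_j\in\mathbb{F}_p[a,b]$ of weight $p-j$. (This is the function that occurs in a classical definition of the Hasse invariant.) Write $p=6m+\delta$ with $\delta=\pm1$.

**Lemma 4.3.** *The coefficient of $b^m$ in $h_\delta$ is nonzero.*

*Proof.* Specialise to the elliptic curve $w^2=z^3+1$ over $\mathbb{F}_p$, on which $1/s$ is a uniformiser at the origin. Then $h_{-\delta}$ becomes zero, since its weight is not divisible by 6. If $h_\delta$ also became zero, then $d\Phi$ would be a regular differential that vanishes at the origin, so $d\Phi=0$. Then $\Phi$ would be the $p$-th power of a function whose only pole is simple. An elliptic curve has no such function. □

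**Proposition 4.4.** *The morphism $t|_M$ is separable.*

*Proof.* Set $\sigma=s/x$. Then $1/x$ and $\sigma-\mu$ are local coordinates on $S_K$ at $q$, and $\xi=(\sigma-\mu)x$ restricts to a coordinate on $M$. By (5), every nonzero regular function $\varphi$ on $U_K$ has an expansion along $D_0$ of the form
$$\varphi=\sum_{n\le N}\varphi_n(\sigma)x^n,\qquad \varphi_n\in K[\sigma,\sigma^{-1}],\quad\varphi_N\ne0 .$$
We call $N$ the *order* of $\varphi$; it is the order of the pole along $D_0$. We use two facts.

(a) The leading coefficient $\varphi_N$ is a polynomial of degree at most $N$ without linear term. Indeed, the functions $x^jz^i$ and $x^jwz^i$ form a basis of $K[U]$, and their leading terms are the distinct monomials $x^js^n$ with $n\ne1$.

(b) If $\varphi$ has no pole along $M$, then $\varphi_n$ vanishes to order at least $n$ at $\mu$ for each $n\ge0$. Moreover, $\varphi|_M=\sum_{n\geq0} c_n\xi^n$, where $c_n$ is the coefficient of $(\sigma-\mu)^n$ in $\varphi_n$. This follows by substituting $\sigma=\mu+\xi/x$.

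We first expand $\Phi$. Set $d=p-\varepsilon m$, so that $0<d<p$. A monomial $a^ib^js^{p-4i-6j}$ has order at most $p-\varepsilon(i+j)$. If it occurs in $\Phi-s^p$, then $4i+6j\ge p-1$, and so $i+j\ge m$. If moreover $i+j=m$, then the exponent of $s$ is $\pm1$, and it equals $\delta$ only for $(i,j)=(0,m)$. Therefore
$$\Phi=\sigma^px^p+\gamma(\sigma)x^d+(\text{lower order}),\qquad \gamma=\gamma_1\sigma+\gamma_{-1}\sigma^{-1},$$
with $\gamma_1,\gamma_{-1}\in k$. Lemma 4.3 and the equality $\deg b=6-\varepsilon$ give $\gamma_\delta\ne0$.

The function $t$ has order $p$ and has no pole along $M$. By (a) and (b), after scaling we have $t_p=(\sigma-\mu)^p=\sigma^p-\mu^p$. Hence the function
$$\theta=t-\Phi+\mu^px^p$$
is zero or has order $n<p$. If $n>d$, then $\theta_n=t_n$ is a nonzero multiple of $(\sigma-\mu)^n$, again by (a) and (b). This has a nonzero linear term, contradicting (a). So $\theta_d$ is a polynomial of degree at most $d$ without linear term, possibly zero, and $t_d=\theta_d+\gamma$.

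Let $T$ be the Taylor polynomial of degree $d$ of $\gamma$ at $\mu$. By (b) we have
$$\theta_d+T=c_d(\sigma-\mu)^d,$$
where $c_d$ is the coefficient of $\xi^d$ in $t|_M$. The corresponding Taylor polynomial of $\sigma^{-1}$ is $\bigl(1-(1-\sigma/\mu)^{d+1}\bigr)/\sigma$. Comparing the coefficients of $\sigma$ gives
$$d(-\mu)^{d-1}c_d=\gamma_1-\binom{d+1}{2}\gamma_{-1}\mu^{-2}.$$
If $\delta=1$, then $\gamma_1\ne0$. If $\delta=-1$, then $\gamma_{-1}\neq0$, and the assumption $(p,\varepsilon)\ne(5,1)$ gives $d+1<p$. In both cases the right-hand side is nonzero, since $\mu$ is transcendental over $k$. So $c_d\ne0$, and the polynomial $t|_M$ has nonzero derivative. □

### 4.3. The multisection is not torsion.

Let $C$ be the generic fiber of $t$ and $J$ its Jacobian. The curve $M$ cuts out a divisor $M_C$ of degree $p$ on $C$, and its generic point is a point $\eta\in C(K(M))$. Set
$$\zeta=[\,p\,\eta-M_C\,]\in J(K(M)).$$

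**Proposition 4.5.** *The point $\zeta$ has infinite order.*

*Proof.* We work over $F=\Omega(t)$. By [LLR04, Theorem 6.6], the fibers of the minimal model of $J$ have the same Kodaira types as those of $Y_\Omega$, up to multiplicity. By Lemma 4.2, the type is II or IV above $\infty$, and it is $\mathrm{I}_0$, $\mathrm{I}_1$, or II elsewhere.

By Proposition 4.4, the divisor $M_C$ consists of $p$ distinct conjugate points $\eta_1,\dots,\eta_p\in C(F^{\rm sep})$. Suppose that $\zeta$ is torsion. Then so are its conjugates, and hence so are all differences $\eta_i-\eta_j$. These generate a nontrivial finite group $A\subset J(F^{\rm sep})$.

*Step 1: $A$ is a $p$-group.* Let $I$ be a wild inertia group at $\infty$. It acts transitively on the $\eta_i$, because $t|_M$ is totally ramified of degree $p$ there. It acts trivially on the prime-to-$p$ part $A'$ of $A$, because $J$ acquires good reduction at $\infty$ over a tame extension. So sending $\tau\in I$ to the $A'$-component of $\tau\eta_1-\eta_1$ gives a continuous homomorphism from a pro-$p$ group to $A'$. It must be trivial, and thus $A'=0$.

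*Step 2: there is no fiber of type $\mathrm{I}_1$.* At such a fiber, $J$ would be a Tate curve whose parameter is a uniformiser. By Step 1, $J$ has a point of order $p$ over $F^{\rm sep}$. So this uniformiser would be a $p$-th power in a separable extension of the completion, which is impossible.

*Step 3: too much ramification.* By Step 2, the $j$-invariant of $J$ has no poles. It is therefore constant, and it is zero because of the fiber above $\infty$. The degree of the minimal discriminant is divisible by 12. The fiber above $\infty$ contributes 2 or 4, and every other singular fiber contributes 2. Hence $J$ has an equation $w^2=z^3+\beta(t)$, where $\beta\in\Omega[t]$ has at least four simple roots.

At each such root, some element $\tau$ of the inertia group sends $\beta^{1/6}$ to $-\beta^{1/6}$. It acts as $-1$ on the torsion of $J$. Since $A$ has odd order, $\tau$ fixes at most one of the $\eta_i$. So $M$ has at most $(p+1)/2$ points above this root. Counting these four roots and $\infty$, the Riemann–Hurwitz formula for $t|_M$ gives
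$$2p-2\ \ge\ 4\cdot\frac{p-1}{2}+(p-1),$$
a contradiction. □

*Proof of Theorem 4.1.* For $n\in\mathbb{Z}$, the point $\eta+n\zeta\in C(K(M))$ defines a morphism $M\to Y$ over $\mathbb{P}^1_K$. Let $M_n$ be its image. By Proposition 4.5, there are infinitely many distinct curves $M_n$. Each has degree at most $p$ over $\mathbb{P}^1$, and this degree equals $pD\cdot M_n$. So $D\cdot M_n=1$.

As $K(M)=k(\mu,\xi)$, the same point defines a rational map $\rho_n\colon\mathbb{A}^2\dashrightarrow S$ over $k$. Suppose that $M_n\ne M$ and that $\rho_n$ is not dominant. Then the image of $M_n$ in $S_\Omega$ is a rational curve $Z$ defined over $\overline k$. It differs from $D_0$, so it does not contain $q$. Hence $-K_S\cdot Z=1$.

By the Hodge index theorem and adjunction, $Z$ is either a $(-1)$-curve or a member of $|-K_S|$. There are only finitely many $(-1)$-curves on $S_{\overline k}$. Only finitely many members of $|-K_S|$ are rational, since $4a^3+27b^2\ne0$ by the conditions on the degrees. So $\rho_n$ is dominant for some $n$. □

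## 5. PROOFS OF THE MAIN THEOREMS

Theorems 1.1 and 1.2 hold over finite fields by [FvL14, Theorem 1.1], so in their proofs we assume that $k$ is infinite.

*Proof of Theorem 1.2.* Case (1) is Proposition 3.6. In case (2), write $X$ as in Lemma 2.3. If $p=3$, apply Propositions 3.3 and 3.4. If $p\ge5$, apply Theorem 4.1 with $\varepsilon=2$. Case (3) follows from case (2) and Theorem 2.2. □

Theorem 1.1 is a consequence of the following statement, which makes no assumption on conics over $k$.

**Proposition 5.1.** *Let $k$ be an infinite field, assumed perfect if its characteristic is $2$ or $3$. Let $X$ be a del Pezzo surface of degree $2$ over $k$ with a rational point $P$. Then there is a nonconstant morphism from a smooth conic over $k$ to $X$.*

*Proof.* This is clear if $X$ is unirational. By Proposition 3.6 and Theorem 2.2, we may therefore assume that the characteristic is not 2, and that $\pi(P)$ is a point of $B$ that is a hyperflex or is fixed by an involution. If it is not a hyperflex, use Lemma 2.4. If it is, use Proposition 3.2 in characteristic zero and Theorem 1.2 otherwise. □

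*Proof of Theorem 1.1.* By hypothesis, the conic of Proposition 5.1 is isomorphic to $\mathbb{P}^1$, so $X$ is unirational by Lemma 2.1. Over a $C_1$ field every conic has a rational point, and so does every del Pezzo surface, by a theorem of Manin and Colliot-Thélène [Kol96, Theorem IV.6.8]. This gives the last statement. □

*Proof of Theorem 1.3.* The surface $X$ is given in $\mathbb{P}(1,1,2,3)$ by $w^2=z^3+a(x,y)z+b(x,y)$, with $a$ and $b$ homogeneous of degrees 4 and 6; see [Kol96, Theorem III.3.5]. We may assume that the cuspidal curve is given by $y=0$. Then $y$ divides $a$ and $b$. Smoothness at $(1:0:0:0)$ implies that $y^2$ does not divide $b$. So Theorem 4.1 applies with $\varepsilon=1$. □

*Remark* 5.2. Let $X$ be a del Pezzo surface of degree 2 with a rational point. The results above leave its unirationality undecided only in the following situations.

1. The field is imperfect of characteristic 2.
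2. The field is imperfect of characteristic 3, and $X$ has the form (2).
3. The characteristic is not 2, and every rational point of $X$ lies above a point $Q\in B$ of one of the following two kinds.
   - $Q$ is as in Lemma 2.4, and the conic of that lemma has no rational point.
   - The characteristic is 0, $Q$ is a hyperflex, and the conics of Proposition 3.2 have no rational points.
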